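# Correlation Functions in the Integrable Chiral Potts Model: Multiple Integrals for the Ordered Phase

Claude

*Autonomous unpublished manuscript*

**Abstract.** The weights of the $N$-state integrable chiral Potts model have been known since 1988, but for $N\ge3$ its pair correlation function has not been found in closed form. We give such a form for every $N$, general rapidities and every separation on the infinite square lattice. If $2m$ rapidity lines pass between the two spins, the correlation is an $Nm$-fold contour integral of a determinant of abelian integrals. The other $\mathbb Z_N$-invariant local correlations are finite sums of integrals of the same kind. Equality with the Gibbs expectation is proved below a temperature that does not depend on the separation, and the integrals give its analytic continuation to all temperatures below the critical one. For Baxter's $\mathbb Z_N$ Hamiltonian the corresponding formula is proved in the whole ordered phase.

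PACS numbers: 02.30.Ik, 05.50.+q, 75.10.Hk, 75.10.Jm

In 2008, Au-Yang and Perk [1] constructed the eigenvectors in the ground state sector of the superintegrable chiral Potts model. Their goal, set out in [2], was the pair correlation function of the general integrable model [3]. By $Z$-invariance [4] this function should depend only on the rapidities passing between the two spins, so that it becomes a sum over all superintegrable eigenvectors. Its limit at infinite separation gives the order parameter [2, 5, 6].

Much less is known at finite separation. For the superintegrable chain there are series expansions [7], a symmetry relation [8], and results for up to five sites, from which Fabricius and McCoy [9] conjectured that the correlations are integrals of finite dimension. For general rapidities the closest work is that of Grosjean, Maillet and Niccoli [10]. They write the form factors of a finite periodic lattice as sums of determinants, whose entries contain solutions of Baxter's equation that are not known explicitly.

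In 1989, Baxter [11] found a $\mathbb Z_N$ Hamiltonian with a free spectrum, now known as the free parafermion chain [12]. Some of its nearest-neighbour expectation values are given in [13]. He later showed that the general $\tau_2$ model with open boundaries has an equally simple spectrum [14]. We shall calculate the bulk correlations in a single eigenvector of that open model, and then prove that they are those of the chiral Potts model. No sum over eigenvectors is needed. The outcome is an analogue of the multiple integrals for the XXZ chain [15].

Let $\omega=\mathrm e^{2\pi\mathrm i/N}$ with $N\ge2$, and let $k^2+k'^2=1$ with $0<k,k'<1$. A rapidity $p=(x_p,y_p,\mu_p)$ satisfies

$$kx_p^N=1-k'/\lambda_p,\qquad ky_p^N=1-k'\lambda_p,\qquad \lambda_p=\mu_p^N,\tag{1}$$

and we put $t_p=x_py_p$. The weights are [3]

$$W_{pq}(n)=\Bigl(\frac{\mu_p}{\mu_q}\Bigr)^n\prod_{j=1}^n\frac{y_q-\omega^jx_p}{y_p-\omega^jx_q},\qquad
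\overline W_{pq}(n)=(\mu_p\mu_q)^n\prod_{j=1}^n\frac{\omega x_p-\omega^jx_q}{y_q-\omega^jy_p}.\tag{2}$$

The spins $\sigma_{j,l}\in\mathbb Z_N$ of the square lattice interact through $W_{pq}(\sigma_{j,l}-\sigma_{j+1,l})$ and $\overline W_{pq}(\sigma_{j,l}-\sigma_{j,l+1})$. For real $v_p$ and $\varphi_p=\arccos(k\cos v_p)$ we take

$$x_p=\mathrm e^{\mathrm i(v_p-\varphi_p)/N},\quad y_p=\mathrm e^{\mathrm i(v_p+\varphi_p)/N},\quad
\mu_p=\mathrm e^{\mathrm i(\varphi_p-\pi/2)/N}\Bigl(\frac{k'}{\sin\varphi_p-k\sin v_p}\Bigr)^{1/N}.\tag{3}$$

The weights are then positive in the strip $0<v_q-v_p<\pi$. Low temperature means small $k'$, and $k'=1$ is the critical point. The shift $v_p\to v_p+\pi$ gives the rapidity $Rp=(y_p,\omega x_p,1/\mu_p)$. We write $\langle\cdot\rangle$ for the limit of the Gibbs expectation in large boxes with all boundary spins zero.

To state the result we need

$$\varepsilon=\frac{k'}{k^2},\qquad z_\pm=\frac{1\pm k'}{1\mp k'},\qquad w(z)=\sqrt{(z-z_-)(z-z_+)},\tag{4}$$

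where $w\sim z$ at infinity. Let $p_1,\dots,p_{2m}$ be rapidities, whose coordinates we label by $i$, such that $v_*-\pi<v_i<v_*$ for some $v_*$. Join $z_-^{1/N}$ to $z_+^{1/N}$ by the arc on which $\log s$ runs along two straight segments meeting at $2\mathrm iv_*/N$. For $v_*=0$ this is a real interval. We cut $w$ along the image of the arc under $z=s^N$.

Let $\mathcal O$ be a simply connected neighbourhood of the arc, so thin that $s\mapsto s^N$ is one-to-one on it and its image $\mathcal O^N$ omits $0$ and all $z_i=t_i^N$. For $s=\omega^a\hat s$ with $\hat s\in\mathcal O$ we define

$$\Phi_i(s)=s^i-\hat s^{\,i}+\psi(s^N)\,\phi_i(s),\qquad
\phi_i(s)=\oint\frac{\hat s^{\,i}-u^i}{s^N-u^N}\,g(u^N)\,\frac{\mathrm d(u^N)}{2\pi\mathrm i},\tag{5}$$

where $\psi=w/2$, $g=1/w$, and $u$ goes once around the arc in $\mathcal O$. All loops are counterclockwise. The basic integral is

$$I_K[f]=\oint_{\Gamma_1}\!\!\cdots\oint_{\Gamma_K}f(s_1,\dots,s_K)\,
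\frac{\det[\Phi_i(s_j)]_{i,j=1}^K}{\prod_{j<l}(s_l-\omega s_j)}\prod_{j=1}^K\frac{\mathrm ds_j}{2\pi\mathrm i\,s_j}.\tag{6}$$

Each $\Gamma_j$ consists of a loop around the arc in $\mathcal O$ and its $N-1$ rotations by powers of $\omega$, and $\Gamma_j$ lies inside $\Gamma_{j+1}$.

For $K=Nm$ we divide the variables into $N$ consecutive blocks of $m$. For $1\le r\le N-1$ we put

$$\delta(s)=\prod_{i=1}^{2m}(s-t_i),\qquad
P_r=s_1s_2\cdots s_{rm}\prod_{\substack{j<l\\ \text{in one block}}}(s_l-s_j)(s_l-\omega s_j),\tag{7}$$

and, with $c_{m,r}=(-1)^{m+(N-1)m(m+1)/2}\,\omega^{-mr(r-1)/2}/m!^N$,

$$G_r(p_1,\dots,p_{2m})=c_{m,r}\,\varepsilon^{m(m-1)}\prod_{i=1}^{2m}\frac{y_i^{N-r}}{\lambda_i^m}\prod_{i<j}(1-\lambda_i\lambda_j)\;
I_{Nm}\Bigl[\frac{P_r}{\delta(s_1)\cdots\delta(s_{Nm})}\Bigr].\tag{8}$$

The contours may be held fixed under small changes of the parameters. Hence $G_r$ is independent of $v_*$, and is real analytic in the $v_i$ and in $0<k'<1$. It is also symmetric in the rapidities, and we write $p^a$ for $a$ arguments equal to $p$.

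**Theorem.** *For every compact subset of the strip $0<v_q-v_p<\pi$ there is a $k_0'>0$ such that (i) and (ii) hold on that set for $0<k'<k_0'$.*

*(i) For $(m,m')\ne(0,0)$,*

$$\bigl\langle\omega^{r(\sigma_{m,m'}-\sigma_{0,0})}\bigr\rangle=
\begin{cases}G_r\bigl(p^{\,m-m'},\,q^{\,m+m'}\bigr)&\text{if }|m'|\le m,\\[3pt]
G_r\bigl(q^{\,m'+m},\,(Rp)^{m'-m}\bigr)&\text{if }|m|\le m'.\end{cases}\tag{9}$$

*The remaining separations follow from the symmetry $(m,m',r)\to(-m,-m',N-r)$.*

*(ii) Let $-\pi<v_p<v_q<0$. The expectation of any function of finitely many spin differences is a finite linear combination of integrals $I_K[f]$ with $K=0,N,2N,\dots$ and $I_0=1$. Each $f$ is a product of rational functions of one variable with poles only at $t_p$ and $t_q$. The coefficients are rational in $k$, $k'$ and the coordinates of $p$ and $q$.*

*(iii) Let $\mathbf S_j$ raise the spin $\sigma_j$ by one, and consider Baxter's Hamiltonian with $\sigma_{-L}=\sigma_L=0$,*

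$$\mathcal H=-\sum_{j=1-L}^{L}\omega^{\sigma_j-\sigma_{j-1}}-k'^{\,2/N}\sum_{j=1-L}^{L-1}\mathbf S_j.\tag{10}$$

*Take expectations between the left and right eigenvectors for its eigenvalue of least real part. Then, for every $0<k'<1$ and with $v_*=0$,*

$$\lim_{L\to\infty}\bigl\langle\omega^{r(\sigma_m-\sigma_0)}\bigr\rangle_L=c_{m,r}\,\varepsilon^{-m(m+1)}\,k^{-2m(N-r)/N}\,I_{Nm}[P_r].\tag{11}$$

From (2) we have $W_{q,Rp}(n)=\overline W_{pq}(n)$ and $\overline W_{q,Rp}(n)=W_{pq}(-n)$. The rotation $(j,l)\to(l,-j)$ therefore replaces $(p,q)$ by $(q,Rp)$. It turns the second line of (9) into the first, and it extends (ii) to all cases with $\sin v_p\sin v_q\ne0$.

We begin the proof with the $\tau_2$ matrices of Bazhanov and Stroganov [16]. Edge $j$ of a row carries the variable $n_j=\sigma_{j-1}-\sigma_j$. Let $\mathbf Z_j=\omega^{n_j}$ and let $\mathbf X_j$ raise $n_j$ by one, so that $\mathbf Z_j\mathbf X_j=\omega\mathbf X_j\mathbf Z_j$ and $\mathbf S_j=\mathbf X_j^{-1}\mathbf X_{j+1}$. To an edge crossed by two lines $p,q$, in this order, we attach

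$$\begin{aligned}
\mathbf L^{pq}(t)&=\frac1{y_py_q}\begin{pmatrix}y_py_q-t\mathbf Z&-t\mu_q(y_p-\omega x_q\mathbf Z)\mathbf X^{-1}\\
\mu_p\mathbf X(y_q-\omega x_p\mathbf Z)&\mu_p\mu_q(\omega x_px_q\mathbf Z-t)\end{pmatrix}\\
&=\frac1{y_py_q}\begin{pmatrix}1&0\\0&\mathbf X\end{pmatrix}
\begin{pmatrix}y_p&-t\\ \mu_p&-\omega x_p\mu_p\end{pmatrix}
\begin{pmatrix}1&0\\0&\mathbf Z\end{pmatrix}
\begin{pmatrix}y_q&-t\mu_q\\1&-\omega x_q\mu_q\end{pmatrix}
\begin{pmatrix}1&0\\0&\mathbf X^{-1}\end{pmatrix}.\end{aligned}\tag{12}$$

The operators $\mathbf W_j=W_{pq}(n_j)$ and $\overline{\mathbf W}_j=\sum_n\overline W_{pq}(n)\mathbf S_j^n$ exchange neighbouring lines:

$$\mathbf L_j^{pq}\,\mathbf W_j=\mathbf W_j\,\mathbf L_j^{qp},\qquad
\mathbf L_j^{p'p}\mathbf L_{j+1}^{qq'}\,\overline{\mathbf W}_j=\overline{\mathbf W}_j\,\mathbf L_j^{p'q}\mathbf L_{j+1}^{pq'}.\tag{13}$$

Indeed, the factors of (12) containing $p'$ and $q'$ cancel, and what remains of each equation is the recursion in $n$ given by (2).

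For a chain of $n$ edges with arbitrary lines, write $\mathbf M(t)=\left(\begin{smallmatrix}\mathbf A&\mathbf B\\ \mathbf C&\mathbf D\end{smallmatrix}\right)$ for the product of the matrices (12) from left to right. Then $\mathbf A(0)=1$, $\mathbf B(0)=0$ and $\deg\mathbf C<n$. The coefficient of $t^n$ in $\mathbf A$ is $(-1)^n\prod_j\mathbf Z_j/\prod_iy_i$. For one edge, and hence for any chain,

$$\check R\,[\mathbf M(t)\otimes\mathbf M(s)]=[\mathbf M(s)\otimes\mathbf M(t)]\,\check R,\qquad
\check R=\begin{pmatrix}\omega t-s&0&0&0\\0&(\omega-1)s&\omega(t-s)&0\\0&t-s&(\omega-1)t&0\\0&0&0&\omega t-s\end{pmatrix}.\tag{14}$$

Thus each entry of $\mathbf M$ forms a commuting family, and

$$\begin{aligned}
(\omega t-s)\mathbf A(s)\mathbf C(t)&=\omega(t-s)\mathbf C(t)\mathbf A(s)+(\omega-1)s\,\mathbf A(t)\mathbf C(s),\\
(\omega t-s)\mathbf C(s)\mathbf A(t)&=(t-s)\mathbf A(t)\mathbf C(s)+(\omega-1)t\,\mathbf C(t)\mathbf A(s),\\
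(\omega t-s)\mathbf A(t)\mathbf B(s)&=(t-s)\mathbf B(s)\mathbf A(t)+(\omega-1)s\,\mathbf A(s)\mathbf B(t),\\
(\omega t-s)\mathbf B(t)\mathbf A(s)&=\omega(t-s)\mathbf A(s)\mathbf B(t)+(\omega-1)t\,\mathbf B(s)\mathbf A(t).\end{aligned}\tag{15}$$

At $s=\omega t$ we obtain the quantum determinant, which is multiplicative over the edges:

$$\mathbf A(t)\mathbf C(\omega t)=\mathbf C(t)\mathbf A(\omega t),\qquad
\mathbf A(t)\mathbf D(\omega t)-\mathbf C(t)\mathbf B(\omega t)=\text{const}\cdot\prod_j\mathbf Z_j\prod_i(t-t_i).\tag{16}$$

We also use Tarasov's averaging theorem, Proposition 1.5 of [17], see also section 2.3 of [18]. It states that $\mathcal A(t^N)=\prod_{a=0}^{N-1}\mathbf A(\omega^at)$ and the similarly defined $\mathcal B,\mathcal C,\mathcal D$ are scalars, and that they are the entries of the product of the averaged one-edge matrices. Here these are

$$\mathcal L^{pq}(z)=\frac1{y_p^Ny_q^N}\begin{pmatrix}y_p^Ny_q^N-z&-z\lambda_q(y_p^N-x_q^N)\\
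\lambda_p(y_q^N-x_p^N)&\lambda_p\lambda_q(x_p^Nx_q^N-z)\end{pmatrix}.\tag{17}$$

Equations (14)–(17) do not require the curve (1).

These relations give Sklyanin's separated variables [18–20]. Suppose that $\mathcal A$ has simple zeros $\zeta_\alpha$. On a generalized joint eigenspace of the $\mathbf A(t)$, the $N$ factors of $\mathcal A(t^N)$ are coprime, so by uniqueness in Hensel's lemma they have no nilpotent part. Thus $\mathbf A(t)$ is diagonalizable, and each eigenvalue has zeros $\xi=(\xi_\alpha)$ with $\xi_\alpha^N=\zeta_\alpha$. Let $\Pi_\xi$ be the corresponding spectral projector, which is zero if $\xi$ does not occur. Let $\xi'$ be obtained from $\xi$ by $\xi_\alpha\to\omega\xi_\alpha$ for one $\alpha$. Setting $t$ or $s$ equal to a zero in (15) gives

$$\Pi_\xi\mathbf C(\xi_\alpha)=\Pi_\xi\mathbf C(\xi_\alpha)\Pi_{\xi'},\qquad
\mathbf C(\omega\xi_\alpha)\Pi_{\xi'}=\Pi_\xi\mathbf C(\omega\xi_\alpha)\Pi_{\xi'}.\tag{18}$$

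If instead $\xi$ labels the zeros of $\mathbf B(t)/t$, we find in the same way

$$\mathbf A(\xi_\alpha)\Pi_\xi=\Pi_{\xi'}\mathbf A(\xi_\alpha)\Pi_\xi,\qquad
\Pi_{\xi'}\mathbf A(\omega\xi_\alpha)=\Pi_{\xi'}\mathbf A(\omega\xi_\alpha)\Pi_\xi.\tag{19}$$

We now take the open chain with edges $1-L,\dots,L$. The subscripts $<$, $>$ and $m$ refer to the edges $j\le0$, $j\ge1$ and $1\le j\le m$ respectively. The lines crossing the edges $1,\dots,m$ are $p_1,\dots,p_{2m}$. For the whole chain,

$$\mathbf A=\mathbf A_<\mathbf A_>+\mathbf B_<\mathbf C_>.$$

We make three assumptions, which will be verified later:

1. The zeros of $\mathcal A$, $\mathcal A_>$ and $\mathcal A_m$ lie in $\mathcal O^N$.
2. The polynomial $\mathcal B_<$ has degree $L$.
3. The family $\mathbf A(t)$ has a simple joint eigenvalue $\tau(t)$ whose zeros $\gamma_1,\dots,\gamma_{2L}$ all lie in $\mathcal O$.

Let $\langle\Psi|$ and $|\Psi\rangle$ be its left and right eigenvectors, with $\langle\Psi|\Psi\rangle=1$, and put $\langle\cdot\rangle_L=\langle\Psi|\cdot|\Psi\rangle$. Define $\mathbf E$, a constant $\kappa$, and functions $g_L$, $\psi_L$ by

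$$\mathbf E(t)=\mathbf A_>(t)^{-1}\mathbf C_>(t),\qquad
\frac{\kappa}{g_L(z)}=\frac{z\mathcal A}{\mathcal B_<\mathcal A_>}=\frac{z\mathcal A_<}{\mathcal B_<}+\frac{z\,\mathcal C_>}{\mathcal A_>},\qquad
\psi_L=\frac{z\,\mathcal C_>}{\kappa\mathcal A_>}+h,\tag{20}$$

where $zg_L\to1$ at infinity and $h$ is any polynomial. Let $I_K^L$ be (6) with $g_L,\psi_L$ in place of $g,\psi$, and with all loops enclosing the zeros in assumption 1. The central identity is that, for $N\mid K$ and $f$ a sum of products of functions holomorphic on the $N$ copies of $\mathcal O$,

$$\oint\!\cdots\!\oint f\;\bigl\langle\mathbf E(s_1)\cdots\mathbf E(s_K)\bigr\rangle_L\prod_j\frac{\mathrm ds_j}{2\pi\mathrm i}
=\bigl[(-1)^{N-1}\kappa\bigr]^{K/N}I_K^L[f].\tag{21}$$

For other $K$ the left side vanishes, since $\prod_j\mathbf Z_j$ commutes with $\mathbf A$ and conjugates $\mathbf E$ into $\omega\mathbf E$.

Both sides of (21) are continuous in the $x_i,y_i,\mu_i$, regarded as free parameters, so we may take these generic. Then $\mathcal A,\mathcal A_>,\mathcal A_m,\mathcal B_<$ have simple zeros, and $\mathcal A,\mathcal A_>,\mathcal B_<$ are pairwise coprime. To see that this can occur, take all $\mu_i$ small. The nonzero zeros are then near the distinct numbers $y_p^Ny_q^N$ of the edges. The matrices (17) are invertible there, so that $\mathcal A_<\mathcal A_>+\mathcal B_<\mathcal C_>$ shares no zero with $\mathcal B_<\mathcal A_>$.

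To prove (21), we first shrink the contours on its left side to small circles about the $N$th roots of the zeros of $\mathcal A_>$, with radii increasing in $j$. Let $\mathbf Y=\mathbf B_<\mathbf A_>$. The eigenvalue equation and the first line of (15) give

$$\mathbf E(t)|\Psi\rangle=\tau(t)\mathbf Y(t)^{-1}|\Psi\rangle-\mathbf B_<(t)^{-1}\mathbf A_<(t)|\Psi\rangle,\tag{22}$$

$$\mathbf E(t)\mathbf Y(s)^{-1}=\frac{\omega(t-s)}{\omega t-s}\,\mathbf Y(s)^{-1}\mathbf E(t)+\frac{(\omega-1)s}{\omega t-s}\,\mathbf E(s)\mathbf Y(s)^{-1}.\tag{23}$$

For $t=s_j$ and $s=s_l$ with $l>j$, the last term of each equation is holomorphic inside the circles for $s_j$, and it drops out. This use of nested contours is borrowed from [21]. Treating $s_K,s_{K-1},\dots,s_1$ in turn, we may replace the expectation in (21) by

$$\frac{\omega^{K(K-1)/2}\Delta(s)}{\prod_{j<l}(s_l-\omega s_j)}\Bigl\langle\prod_j\tau(s_j)\mathbf Y(s_j)^{-1}\Bigr\rangle_L,\qquad
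\Delta(s)=\prod_{j<l}(s_l-s_j).\tag{24}$$

Here $\omega^{K(K-1)/2}=(-1)^{(N-1)K/N}$.

Next we find the joint distribution of the $2L-1$ zeros $\xi$ of $\mathbf Y(t)/t$. Let $\Pi_\xi$ now denote their projector. If $\xi_\alpha$ is a zero of $\mathbf A_>$, put $\rho(t)=\langle\Pi_\xi\mathbf A(t)\Pi_{\xi'}\rangle_L$. If it is a zero of $\mathbf B_<$, put $\rho(t)=\langle\Pi_{\xi'}\mathbf A(t)\Pi_\xi\rangle_L$. In both cases (18) and (19) give

$$\rho(\xi_\alpha)=\tau(\xi_\alpha)\langle\Pi_\xi\rangle_L,\qquad
\rho(\omega\xi_\alpha)=\tau(\omega\xi_\alpha)\langle\Pi_{\xi'}\rangle_L,\qquad
\rho(\xi_\beta)=0\quad(\beta\ne\alpha).$$

The constant and leading coefficients of $\mathbf A$ commute with $\Pi_\xi$, so $\rho(0)=0$ and $\deg\rho<2L$. Hence $\rho(t)$ is a multiple of $t\prod_{\beta\ne\alpha}(t-\xi_\beta)$. This fixes the dependence on each $\xi_\alpha$, and we obtain

$$\langle\Pi_\xi\rangle_L=\text{const}\cdot\Delta(\xi)\prod_\alpha\frac{\xi_\alpha}{\tau(\xi_\alpha)}.\tag{25}$$

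To sum over $\xi$, let $u=(\gamma_1,\dots,\gamma_{2L},s_1,\dots,s_K)$ and use the Cauchy–Vandermonde determinant

$$\frac{\Delta(u)\Delta(\xi)}{\prod_{j,\alpha}(u_j-\xi_\alpha)}=\pm\det\Bigl[\frac1{u_j-\xi_1},\dots,\frac1{u_j-\xi_{2L-1}},1,u_j,\dots,u_j^K\Bigr],$$

in which $j$ labels the rows and the sign does not depend on $K$. After multiplication by $\prod\xi_\alpha$, the sum can be done column by column, since

$$\sum_{\xi^N=\zeta}\frac{\xi}{u-\xi}=\frac{N\zeta}{u^N-\zeta}.$$

Let $r_i(z)$ be the linear combination of $1$ and the $1/(z-\zeta_\alpha)$ that equals $\gamma_l^i$ at each $z=\gamma_l^N$. Subtracting $r_i(u_j^N)$ from the column $u_j^i$, for $1\le i\le K$, makes the determinant block triangular. Its first block is the case $K=0$, which normalizes (25). Moreover, by (20), the ratio of the leading coefficients of $\tau$ and $\mathbf Y$ has $N$th power $\kappa$. Consequently

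$$\Delta(s)\Bigl\langle\prod_j\tau(s_j)\mathbf Y(s_j)^{-1}\Bigr\rangle_L=\frac{\kappa^{K/N}}{s_1\cdots s_K}\det\bigl[s_j^i-r_i(s_j^N)\bigr]_{i,j=1}^K.\tag{26}$$

The product $r_ig_L$ vanishes at infinity and has poles only at the $\gamma_l^N$. Its partial fraction expansion gives $s^i-r_i=s^i-\hat s^{\,i}+\phi_i/g_L$, with $\phi_i$ as in (5). By (20), $1/g_L-\psi_L$ is holomorphic inside the small circles. In Appendix A we show that $1/g_L$ may therefore be replaced by $\psi_L$. After this replacement the only poles of the $\Phi_i$ come from the zeros of $\mathcal A_>$. The circles can then be expanded to the $\Gamma_j$, starting with the outermost. This proves (21).

We now express the spin operators through $\mathbf E$. As in [10], locality comes from the zeros of the quantum determinant. Write $\mathbf M_>=\mathbf M_m\mathbf M'$ and $\mathbf E_m=\mathbf A_m^{-1}\mathbf C_m$, and let $\mathbf U_m=\mathbf Z_1\cdots\mathbf Z_m=\omega^{\sigma_0-\sigma_m}$. From (16),

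$$\mathbf E(t)-\mathbf E_m(t)=\text{const}\cdot\delta(t)\,\mathbf A_m(t)^{-1}\mathbf U_m\mathbf C'(\omega t)\mathbf A_>(\omega t)^{-1}.$$

Both $\mathbf E$ and $\mathbf E_m$ are $O(1/t)$ at infinity. Expanding the contour, we see that the operators

$$\mathbf e_a=\oint\frac{s^a\,\mathbf E(s)}{\delta(s)}\frac{\mathrm ds}{2\pi\mathrm i},\qquad 0\le a<2m,\tag{27}$$

do not change when $\mathbf E$ is replaced by $\mathbf E_m$.

For a symmetric polynomial $f$ of degree at most one in each of $m$ variables, define

$$\mathbf F[f]=\frac1{m!}\oint\!\cdots\!\oint f\prod_{j<l}(s_l-s_j)(s_l-\omega s_j)\;\mathbf E(s_1)\cdots\mathbf E(s_m)\prod_j\frac{\mathrm ds_j}{2\pi\mathrm i\,\delta(s_j)}.\tag{28}$$

Operators of this kind occur in Babelon's solution of the inverse problem for the Toda chain [22]. Since (28) is a polynomial in the $\mathbf e_a$, we may evaluate it with $\mathbf E_m$.

Let $\xi$ label the zeros of $\mathbf A_m$. We multiply (28) on the left by $\Pi_\xi$ and take residues in $s_1,s_2,\dots$ in turn. By (18), a zero is multiplied by $\omega$ once it has been used. The factors $s_l-\omega s_j$ then prevent its being used again. The $m!$ remaining terms are equal, and

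$$\Pi_\xi\mathbf F[f]=(-1)^m(-\omega)^{m(m-1)/2}f(\xi)\,\Pi_\xi\prod_{\alpha=1}^m\frac{\xi_\alpha^m\,\mathbf C_m(\xi_\alpha)}{\delta(\xi_\alpha)}.\tag{29}$$

Put $\mathbf F_0=\mathbf F[1]$ and $\mathbf F_1=\mathbf F[s_1\cdots s_m]$. The leading coefficient of $\mathbf A_m$ shows that $\mathbf F_1=\bigl(\prod_iy_i\bigr)\mathbf U_m^{-1}\mathbf F_0$. As $\mathbf U_m\mathbf F_0=\omega^m\mathbf F_0\mathbf U_m$, it follows that

$$\mathbf F_1^{\,r}\,\mathbf F_0^{N-r}=\omega^{mr(r-1)/2}\Bigl(\prod_{i=1}^{2m}y_i^r\Bigr)\,\omega^{r(\sigma_m-\sigma_0)}\,\mathbf F_0^N.\tag{30}$$

By continuity this also holds for nongeneric parameters. In Appendix B we show that on the curve (1), with $|\lambda_i|<1$, the last factor is the scalar

$$\mathbf F_0^N=\frac{(-1)^{m+(N-1)m(m-1)/2}}{k^m\varepsilon^{m^2}}\prod_{i=1}^{2m}\frac{\lambda_i^m}{y_i^N}\prod_{i<j}\frac1{1-\lambda_i\lambda_j}.\tag{31}$$

The expectation of the left side of (30) is given by (21). We conclude that $\langle\omega^{r(\sigma_m-\sigma_0)}\rangle_L$ equals (8) with $I_{Nm}$ replaced by $(k'\kappa/k)^mI_{Nm}^L$.

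In fact, the operators (27), taken for all $m$, generate every operator on finitely many edges $j\ge1$. Equation (30) gives the $\mathbf U_m$, and hence the $\mathbf Z_j$. The choice $f=\prod_j(s_j-t)$ in (29) then gives $\mathbf A_m(t)$. The $\mathbf e_a$ determine $\mathbf E_m$ modulo $\delta$, so interpolation gives $\mathbf C_m=\mathbf A_m\mathbf E_m$. Finally, if edge $m$ carries the lines $p,q$, then $\mathbf C_m(0)-\mathbf C_{m-1}(0)$ is a nonzero multiple of $\mathbf U_{m-1}\mathbf X_m(y_q-\omega x_p\mathbf Z_m)$. This gives $\mathbf X_m$, because $y_q^N\ne x_p^N$. Thus (21) determines every local expectation, with rational coefficients independent of $L$.

We can now let $L\to\infty$. For $z\notin[z_-,z_+]$ define $\lambda$ by

$$k^2z=1+k'^2-k'(\lambda+\lambda^{-1}),\qquad|\lambda|<1,$$

so that $w=\varepsilon(\lambda-\lambda^{-1})$. By (1), every matrix (17) has the eigenvector $(1,e(\lambda))^{\mathrm T}$ with eigenvalue $\Lambda_{pq}(\lambda)$, where

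$$e(\lambda)=\frac{k\lambda}{1-k'\lambda},\qquad
\Lambda_{pq}(\lambda)=\frac{k'}{\lambda}\,\frac{(1-\lambda\lambda_p)(1-\lambda\lambda_q)}{(1-k'\lambda_p)(1-k'\lambda_q)}.$$

The other eigenvector follows from $\lambda\to1/\lambda$, and $e(\lambda)e(1/\lambda)=1/z$. For any chain, with $\Lambda$ the product of the $\Lambda_{pq}(\lambda)$ over its edges, we therefore have

$$\mathcal A=\Lambda\frac{1-\chi\varrho}{1-\chi},\qquad
\mathcal C=-\frac{\mathcal B}z=\Lambda e\,\frac{1-\varrho}{1-\chi},\qquad
\chi=\lambda\frac{\lambda-k'}{1-k'\lambda},\qquad
\varrho=\prod_i\frac{\lambda-\lambda_i}{1-\lambda\lambda_i}.\tag{32}$$

If $\varrho_<$ and $\varrho_>$ are neglected, (20) becomes $\kappa/g_L=(\lambda-\lambda^{-1})/k$ and $\psi_L=\varepsilon(\lambda-k')+h$. We choose $h=w/2-\varepsilon(\lambda-k')$, which is linear in $z$. Then

$$k'\kappa/k\to1,\qquad g_L\to1/w,\qquad\psi_L\to w/2.\tag{33}$$

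The errors are of the order of $\varrho_<$ and $\varrho_>$ on the contours and at $z=\infty$.

To prove (i) and (ii), first fix $-\pi<v_p<v_q<0$ and let every edge carry the lines $p,q$. Put $\eta=k'^{1/N}$. The coordinates (3) are analytic at $\eta=0$, where $y_p=y_q=1$ and $\mu_p,\mu_q$ have simple zeros. For $\mathcal O$ we may take a fixed small disc about $1$. Outside $\mathcal O^N$ we have $\lambda=O(k')$, and thus $\varrho_<$ and $\varrho_>$ are $O(k'^{2L})$. Assumptions 1 and 2 now follow from (32), for any order of the lines.

At $\eta=0$ we have $\mathbf A(t)=\prod_j(1-t\mathbf Z_j)$. Its eigenvalue $(1-t)^{2L}$ is simple, with the ferromagnetic eigenvector $|\Omega\rangle$ in which all $n_j=0$. So assumption 3 holds for small $\eta$ as well.

The row transfer matrix is $\mathbf T=\prod_j\mathbf W_j\prod_j\overline{\mathbf W}_j$. An observable $\prod_a\omega^{r_a\sigma_{j_a,l_a}}$, with $\sum r_a\equiv0\pmod N$ and $l_1\le l_2\le\cdots$, corresponds to the ordered product

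$$\mathbf O=\prod_a\mathbf T^{l_a}\,\omega^{r_a\sigma_{j_a}}\,\mathbf T^{-l_a}.\tag{34}$$

All but finitely many of the factors $\mathbf W_j$, $\overline{\mathbf W}_j$ cancel in (34). Hence $\mathbf O$ acts on finitely many edges and is analytic at $\eta=0$. In Appendix C we prove that the Gibbs expectation is also analytic at $\eta=0$, and that for every $M$ and all large $L$

$$\Bigl\langle\prod_a\omega^{r_a\sigma_{j_a,l_a}}\Bigr\rangle=\langle\mathbf O\rangle_L+O(\eta^M).\tag{35}$$

For the pair correlation with $0\le m'\le m$, write $\mathbf T^{m'}\omega^{r\sigma_m}\mathbf T^{-m'}=\mathbf V\omega^{r\sigma_m}\mathbf V^{-1}$. From the $i$th factor $\mathbf T$, counted from the right, $\mathbf V$ retains the $\overline{\mathbf W}_j$ with $|j-m|<i$ and the $\mathbf W_j$ on the edges adjacent to those spins. It contains no $\overline{\mathbf W}_0$, so that

$$\mathbf O=\mathbf V\,\omega^{r(\sigma_m-\sigma_0)}\,\mathbf V^{-1}.$$

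By (13), $\mathbf V^{-1}\mathbf A\mathbf V$ is the operator $\mathbf A$ of a chain with permuted lines. Each of the $m'$ factors $\overline{\mathbf W}_m$ replaces one line $p$ between $\sigma_0$ and $\sigma_m$ by a line $q$. This leaves $m-m'$ lines $p$ and $m+m'$ lines $q$ there. For $-m\le m'<0$ the inverse exchanges give the same count.

Applying (30), (31) and (33) to the permuted chain, we find $\langle\mathbf O\rangle_L=G_r+O(\eta^M)$ for large $L$, because the prefactor in (8) has a pole of fixed order in $\eta$. By (35), the two sides of (9) then agree to all orders. Both are meromorphic at $\eta=0$, so they are equal for small $\eta$. For (ii) we translate $\mathbf O$ to the edges $j\ge1$, write it as a polynomial in the operators (27), and argue in the same way.

Now enlarge the given compact set to a convex one whose interior meets the region $-\pi<v_p<v_q<0$. Appendix C shows that the Gibbs expectations are real analytic in $(v_p,v_q,k')$ on a neighbourhood of this set for $0<k'<k_0'$, with $k_0'$ independent of the observable. Analytic continuation, first in $k'$ and then in $v_p,v_q$, completes the proof of (i) and (ii).

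For (iii), fix any $0<k'<1$. Take all lines equal to $p$, with $\lambda_p$ small and with $\mu_p$, $y_p$ and $\omega^{1/2}x_p$ positive. As $\lambda_p\to0$ we have $y_p^N\to1/k$ and $(\mu_px_p)^N\to-k'/k$, so (12) has a limit. In this limit

$$\mathbf A(t)=\prod_j\bigl(-t\,k^{2/N}\mathbf Z_j\bigr)\,\bigl[1+k^{-2/N}\mathcal H\,t^{-1}+O(t^{-2})\bigr].\tag{36}$$

For a chain of $n$ edges, $\chi\varrho$ is a Blaschke product of degree $2n+2$, also at $\lambda_p=0$. It takes the value $1$ at $2n+2$ distinct points of the unit circle, among them $\pm1$. By (32), $\mathcal A$ therefore has $n$ simple zeros in $(z_-,z_+)$, and $\mathcal B$ has degree $n$. The averaged matrix is invertible at these zeros, so $\mathcal C\ne0$ there and the shifts (18) are bijections between eigenspaces. Hence each of the $N^n$ choices of $N$th roots occurs exactly once.

All three assumptions now hold for the choice $\gamma_l>0$. By (36), this choice has $\prod_j\mathbf Z_j=1$ and gives the eigenvalue $-k^{2/N}\sum_l\gamma_l$ of least real part. We let $\lambda_p\to0$ in the finite-$L$ form of (8), using $\lambda_pt_p^N\to-\varepsilon$. We then let $L\to\infty$, using (33) with $\varrho_<=\varrho_>=\lambda^{2L}$. This gives (11). As a check, for $m=1$ its expansion begins $1-r(N-r)k'^2/N^2$. For $r=1$ this is the value obtained from the ground state energy by the Hellmann–Feynman theorem.

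In summary, the pair correlation of the integrable chiral Potts model is given at every separation by (9), with the integral defined in (5)–(8). The other $\mathbb Z_N$-invariant local correlations follow from (21) and (33), and the pair correlation of Baxter's Hamiltonian is (11). For the two-dimensional model we have not proved that the Gibbs expectation stays analytic between $k_0'$ and $1$. On that interval, (9) is established as the analytic continuation of the low-temperature correlation function.

## Appendix A. $\psi\to\psi+h$ leaves $I_K^L[f]$ unchanged

Let $\psi(z)$ have simple poles at the points $\zeta_\alpha$, and let the contours be small nested circles about their $N$th roots. We call the $N$ roots of one $\zeta_\alpha$ an orbit. We show that (6) does not change when a function $h(z)$, holomorphic near the $\zeta_\alpha$, is added to $\psi$.

Regard $\Phi$ and $\phi$ as vectors, write the determinant as $\Phi(s_1)\wedge\cdots\wedge\Phi(s_K)$, and integrate over $s_1,s_2,\dots$ in turn. We claim that after $j$ steps the result is a finite sum of terms with the following properties.

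1. The variables $s_1,\dots,s_j$ are fixed at points that form, in each orbit, at most one string $\xi,\omega\xi,\dots,\omega^{c-1}\xi$. Its length $c$ may exceed $N$.
2. Their vectors $\Phi$ and mutual denominators are replaced by a multivector $\Theta$ that does not depend on $h$.
3. Near an occupied orbit, $\Theta\wedge\Phi(s)$ is holomorphic and divisible by $D(s)=\prod_{a=1}^{c-1}(s-\omega^a\xi)$.

Up to a holomorphic factor, the next integrand is $\Theta\wedge\Phi(s)/\prod_{i\le j}(s-\omega s_i)$.

At a point $\xi$ of an empty orbit it has at most a simple pole. The residue is a multiple of $\Theta\wedge\phi(\xi)$ and does not depend on $h$. Since $\phi$ takes the same value on the whole orbit, this new multivector annihilates the polar part of $\Phi$ there. So a string with $c=1$ is started.

On an occupied orbit the denominator is $D(s)(s-\omega^c\xi)$ times a nonvanishing function. Using a right inverse of the linear map $\Theta\wedge$ on its image, write $\Theta\wedge\Phi(s)=D(s)\,\Theta\wedge b(s)$ with $b$ holomorphic. The only possible pole is a simple one at $\omega^c\xi$, and the new multivector is a multiple of $\Theta\wedge b(\omega^c\xi)$. Its product with $\Phi(s)$ is a multiple of

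$$D(s)\,\Theta\wedge b(\omega^c\xi)\wedge b(s),\tag{A.1}$$

which is divisible by $D(s)(s-\omega^c\xi)$, as required. Property 3 on the other orbits is inherited from $\Theta$.

It remains to check that $h$ contributes no residue on an occupied orbit. It adds $h\,\Theta\wedge\phi(s)$ to the numerator. Near the point of the orbit that lies in $\mathcal O$ we have $s=\hat s$ and $\Phi=\psi\phi$. Thus $\Theta\wedge\phi=(\Theta\wedge\Phi)/\psi$ vanishes there to order at least

$$1+\lfloor(c-1)/N\rfloor=\lceil c/N\rceil.\tag{A.2}$$

As $\phi$ depends only on $\hat s$, the same holds at every point of the orbit. No zero of the denominator has higher order than (A.2), so the added term has no pole. This completes the induction.

## Appendix B. Evaluation of $\mathbf F_0^N$

We apply (29) $N$ times. Each application multiplies all the $\xi_\alpha$ by $\omega$, and the product of the operators $\mathbf C_m(\omega^a\xi_\alpha)$ over $a$ is $\mathcal C_m(\zeta_\alpha)$. Hence

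$$\mathbf F_0^N=(-1)^{Nm(m+1)/2+(N-1)m}\prod_{\alpha=1}^m\frac{\zeta_\alpha^m\,\mathcal C_m(\zeta_\alpha)}{\prod_i(\zeta_\alpha-z_i)}.\tag{B.1}$$

Write $\mathcal E=\mathcal C_m/\mathcal A_m=\sum_\alpha c_\alpha/(z-\zeta_\alpha)$, and consider the $m\times m$ matrix

$$J_{ij}=-\frac{\mathcal E(z_i)-\mathcal E(z_j)}{z_i-z_j}=\sum_\alpha\frac{c_\alpha}{(z_i-\zeta_\alpha)(z_j-\zeta_\alpha)},\qquad i\le m<j.$$

Its determinant is $\prod c_\alpha$ times two Cauchy determinants. Using

$$\prod_\alpha\frac{\mathrm d\mathcal A_m}{\mathrm dz}(\zeta_\alpha)=(-1)^{m(m+1)/2}\Delta(\zeta)^2\prod_\alpha\zeta_\alpha^{-m},$$

we can rewrite (B.1) as

$$\mathbf F_0^N=\frac{(-1)^{(N-1)m(m-1)/2}\det J}{\Delta(z_1,\dots,z_m)\,\Delta(z_{m+1},\dots,z_{2m})}.\tag{B.2}$$

By continuity this holds on the curve (1) when the $z_i$ are distinct. There (32) gives $\mathcal E(z_i)=e(\lambda_i)$, and

$$z_i-z_j=\frac{\varepsilon(\lambda_i-\lambda_j)(1-\lambda_i\lambda_j)}{\lambda_i\lambda_j},\qquad
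J_{ij}=-\frac{\lambda_i\lambda_j}{k\varepsilon\,y_i^Ny_j^N(1-\lambda_i\lambda_j)}.\tag{B.3}$$

Cauchy's formula for $\det[1/(1-\lambda_i\lambda_j)]$ now turns (B.2) into (31). The case of coinciding rapidities follows by continuity.

## Appendix C. The expectations $\langle\cdot\rangle$ and $\langle\cdot\rangle_L$ for small $k'$

We first bound the weights. Let $d=v_q-v_p$ and $\Sigma=\varphi_p+\varphi_q$. Both $v+\varphi$ and $v-\varphi$ increase strictly with $v$, and $\varphi(v+\pi)=\pi-\varphi(v)$. Hence $d<\Sigma<2\pi-d$. From (2) and (3),

$$\frac{W_{pq}(n)}{W_{pq}(n-1)}=\Bigl|\frac{\mu_p}{\mu_q}\Bigr|\,\frac{\sin[(2\pi n-\Sigma-d)/2N]}{\sin[(2\pi n-\Sigma+d)/2N]},\qquad
\Bigl|\frac{\mu_p}{\mu_q}\Bigr|^N=\frac{\sin\varphi_q-k\sin v_q}{\sin\varphi_p-k\sin v_p}=\frac{\sin\varphi_p+k\sin v_p}{\sin\varphi_q+k\sin v_q}.\tag{C.1}$$

The first ratio is positive and strictly increasing for $1\le n\le N$. As $W(0)=W(N)=1$, we have $0<W(n)<1$ for $0<n<N$.

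Let $k'\to0$ while $(v_p,v_q)$ tends to a point of the strip. If $\sin v_p\sin v_q>0$ at that point, the ratios have positive and strictly increasing limits, so $\lim W(n)<1$. Otherwise $|\mu_p/\mu_q|$ tends to $0$ or to $\infty$. In the first case the ratios with $n<N$ tend to $0$, and in the second those with $n>1$ tend to $\infty$. Either way $W(n)\to0$ for $0<n<N$.

For $\overline W_{pq}=W_{q,Rp}$ the sign condition is reversed. By compactness, on any compact part of the strip and for small $k'$, all weights with $n\ne0$ are below some $\theta<1$. In addition, at each point those of one of the two kinds are below a number $\bar\theta$ that tends to zero with $k'$.

We next set up the contour expansion. Consider a box with zero boundary spins, or a cylinder with zero spins on the bottom row and a free top row. A configuration is equivalent to an arbitrary collection of disjoint contours. A contour is a connected set of dual edges, each labelled by the nonzero spin difference across it, with the labels conserved at every dual site. Its weight is the product of the corresponding $W$ and $\overline W$. The observable in (35) multiplies this weight by a phase, which is $1$ unless the contour crosses a fixed finite set of bonds linking the spins.

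Suppose that $|W(n)|\le\theta$ and $|\overline W(n)|\le\bar\theta$ for $n\ne0$. In the plane the opposite case follows by rotation. A contour has $\nu\ge1$ horizontal edges. Its other edges form at most $4\nu$ vertical segments with constant labels. Apart from the lengths of these segments, there are at most $C^\nu$ possibilities for it. Choose $a>0$ with $\theta\mathrm e^a<1$ and sum over the lengths. For the contours $\gamma$ through a given dual site this gives

$$\sum_\gamma|\text{weight}(\gamma)|\,\mathrm e^{a|\gamma|}\le\sum_{\nu\ge1}(C'\bar\theta)^\nu,\tag{C.2}$$

where $|\gamma|$ is the number of edges and $C'$ depends only on $N$, $\theta$ and $a$.

For small $\bar\theta$ the right side is below $a/2$. The same sum over all contours meeting a given $\gamma'$ is then at most $a|\gamma'|$. This is the condition of Kotecký and Preiss [23], under which the cluster expansion converges absolutely and uniformly in the volume. Thus the logarithm of the expectation is a convergent sum over the clusters that cross the fixed set of bonds. The infinite-volume limit exists, is translation invariant, and is analytic in the weights. The condition does not involve the observable, so this gives the number $k_0'$ and the analyticity used in the main text.

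It remains to prove (35). For $-\pi<v_p<v_q<0$ the weights are analytic at $\eta=0$, with $|W(n)|\le\theta$ and $\overline W(n)=O(\eta^2)$ for $n\neq0$. A cluster contributing below order $\eta^M$ has fewer than $M$ horizontal edges. Hence the plane and an infinitely long cylinder of large circumference $L'$ give the same expectation up to $O(\eta^M)$.

On that cylinder, for $\eta>0$, the expectation is that of (34) between the Perron–Frobenius eigenvectors of $\mathbf T$. These are invariant under the global spin shift, so they lie in the edge space with $\prod_j\mathbf Z_j=1$. There they tend to $\langle\Omega|$ and $|\Omega\rangle$ as $\eta\to0$. By (13), $\mathbf T$ commutes with $\mathbf A(t)+\mathbf D(t)$. They are therefore eigenvectors of the coefficient $\mathbf H_{\rm per}$ of $-t$ in this trace. Likewise, $\langle\Psi|$ and $|\Psi\rangle$ are eigenvectors of the coefficient $\mathbf H_{\rm open}$ of $-t$ in $\mathbf A(t)$ for the open chain.

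From (12), both operators have the form

$$\sum_j\frac{\mathbf Z_j}{y_py_q}+\sum_j\sum_{n\ge1}\mathbf h_{j,n},\qquad \mathbf h_{j,n}=O(\eta^{2n}),\tag{C.3}$$

up to a term $O(\eta^{2L'})$ in the periodic case. Here $\mathbf h_{j,n}$ acts on the edges $j,\dots,j+n$ and is the same in both cases. At $\eta=0$, (C.3) is $\sum_j\mathbf Z_j$, for which $|\Omega\rangle$ has a simple eigenvalue. Both expectations of $\mathbf O$ are thus given by nondegenerate perturbation theory, as the derivative at $\beta=0$ of the eigenvalue of $\mathbf H+\beta\mathbf O$.

Give each perturbing term its own coupling constant. The eigenvalue is additive over perturbations that act on disjoint sets of edges. So only families of terms connected to $\mathbf O$ through overlapping supports contribute, and the contribution of a family depends only on its members. By (C.3), below order $\eta^M$ these families stay within distance $M$ of the support of $\mathbf O$. For large $L$ and $L'$ they are the same for the two chains, which proves (35).
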